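\documentclass[10pt,a4paper,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[linktocpage]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\mms}{\mathsf{M}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\rmd}{\mathrm{d}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Life}{\mathrm{Life}}
\newcommand{\Sig}{\widetilde{\Sigma}}
\newcommand{\fin}{\hfill{\footnotesize$\blacksquare$}}
\DeclareMathOperator{\supp}{spt}
\DeclareMathOperator{\diam}{diam}
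\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{A sharp singularity theorem for expanding universes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Hawking's singularity theorem to expanding initial data. Let a spacetime of dimension $n+1$ obey the strong energy condition, and let $\Sigma$ be a compact Cauchy hypersurface whose universal cover has Cheeger constant $\Ch$. If the mean curvature of $\Sigma$ is less than $n\,\Ch/(n-1)$, then all observers have uniformly bounded future lifetime. The threshold is sharp: when it is positive, only the Milne universe attains it and lives forever. The singularity theorem also holds for noncompact $\Sigma$ with a Sobolev inequality. No symmetry, matter model, or bound on the shear is assumed. The proof tests the distributional d'Alembertian of the Lorentz distance to a point against functions of the Lorentz distance from $\Sigma$.

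As applications, we show that topology forces expansion. A Lorentzian version of Milnor's theorem bounds the growth of the fundamental group by the growth of spatial volume. In a closed universe of infinite lifetime, that volume is at least $t^{1-o(1)}$ at age $t$ unless the fundamental group is virtually nilpotent, and this exponent is optimal. In $3+1$ dimensions, we classify the orientable topologies which allow a smaller exponent.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Objective}\label{Sub:Objective}
Under the strong energy condition, a universe which contracts uniformly at one instant ends in finite time. This is Hawking's singularity theorem \cite{hawking}. Since gravity attracts, one expects the same fate for a universe which expands too slowly. The purpose of this article is to prove that such an escape velocity exists and to bound it sharply by the intrinsic geometry of space. We then determine how fast the topology of a closed universe forces it to expand if it does live forever.

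The following framework is in force throughout.
\begin{itemize}
\item $(\mms,g)$ is a smooth, connected, globally hyperbolic spacetime of dimension $n+1\geq 3$ and signature $+,-,\dots,-$.
\item It obeys the \emph{strong energy condition}: $\Ric(v,v)\geq 0$ for every timelike vector $v$.
\item $\Sigma$ is a smooth spacelike Cauchy hypersurface with Riemannian metric $g_\Sigma$, area measure $\hh$, and universal cover $\Sig$. Its mean curvature $H$ is the divergence of the future unit normal, so that $H>0$ means expansion.
\end{itemize}
The \emph{lifetime} $\Life(\Sigma)\in(0,\infty]$ is the supremum of the lengths of future directed timelike curves starting on $\Sigma$. If it is finite, every timelike geodesic is future incomplete. We never assume completeness. In particular, a spacetime of infinite lifetime may contain black holes.

\subsection{Motivation}

\subsubsection{Ricci curvature and topology in Riemannian signature}
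The \emph{Cheeger constant} of a Riemannian manifold $N$ is
\begin{align*}
\Ch(N) := \inf \frac{\int_N \vert\nabla u\vert}{\int_N u},
\end{align*}
where $u$ ranges over the nonzero, nonnegative Lipschitz functions with compact support. Equivalently, it is the infimal ratio of perimeter to volume among precompact domains. By Brooks \cite{brooks-group}, the universal cover of a closed manifold has positive Cheeger constant if and only if the fundamental group is nonamenable.

Volume comparison on the universal cover has two classical consequences for a closed $n$-manifold. If $\Ric\geq 0$, its fundamental group has polynomial growth of degree at most $n$, by Milnor \cite{milnor}. If $\Ric\geq -(n-1)\,\theta^2$ with $\theta>0$, the volume entropy, and hence the Cheeger constant of the cover, is at most $(n-1)\,\theta$. Ledrappier--Wang \cite{ledrappier-wang} proved that equality characterizes constant curvature.

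\subsubsection{Mean curvature and singularities in Lorentzian signature}
Comparison geometry has produced many versions of Hawking's theorem. They include the volume estimates of Treude--Grant \cite{treude-grant} and Graf--Sormani \cite{graf-sormani}, the synthetic theorem of Cavalletti--Mondino \cite{cavalletti-mondino}, and the volume singularity theorems of Garc\'ia-Heveling \cite{garcia-heveling} and Braun \cite{braun}. The last of these derives from a Heintze--Karcher inequality, proved in \cite{braun} along with an exact formula for the d'Alembertian of Lorentz distance functions.

These arguments study one normal geodesic at a time. Under the strong energy condition alone, they give a singularity only for negative mean curvature, since a single geodesic with $H>0$ need not focus. The borderline case $H\leq 0$ for compact $\Sigma$ goes back to Bartnik \cite{bartnik}. The topological singularity theorems of Andersson--Galloway \cite{andersson-galloway} and Galloway--Ling \cite{galloway-ling} likewise place the singularity in the contracting time direction. So does the recent theorem of Cavalletti--Mondino \cite{cavalletti-mondino-asymptotic}, which bounds the past by the asymptotic expansion in the future.

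\subsubsection{Closed universes which live forever}
Bartnik's splitting conjecture, proved by Minguzzi--Ohanyan--Takahashi \cite{mot}, says that a closed universe in our framework which is timelike complete in both time directions is a static product. This leaves the one-sided problem of describing the universes with an infinite future.

For constant mean curvature slices of $3+1$ vacuum spacetimes, Fischer--Moncrief \cite{fischer-moncrief} and Anderson \cite{anderson} bound the rescaled volume from below by the Yamabe invariant. That bound uses the constraint equations and is positive only in the presence of a hyperbolic piece. For volume monotonicity in future complete cosmologies, see Minguzzi \cite{minguzzi}. We know of no earlier result which deduces a rate of expansion from the fundamental group and the strong energy condition alone.

The Riemannian theorems cannot be applied to the slices, because the strong energy condition does not restrict their curvature. Indeed, for any closed $(\Sigma,g_\Sigma)$ and any symmetric tensor $k$, the metric $\rmd t^2-(g_\Sigma+2t\,k-Ct^2g_\Sigma)$ obeys it near $t=0$ once $C$ is large.

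\subsection{Contributions}

\subsubsection{The singularity theorem}
We say $\Sigma$ satisfies the \emph{Sobolev inequality} with constant $K$ if every Lipschitz function $u$ on $\Sigma$ with compact support obeys
\begin{align}\label{Eq:Sobolev}
\Big[\int_\Sigma \vert u\vert^{n/(n-1)}\d\hh\Big]^{(n-1)/n} \leq K\int_\Sigma \big[\vert\nabla^\Sigma u\vert + \vert u\vert\big]\d\hh.
\end{align}
This holds on complete manifolds with Ricci curvature bounded below and uniformly noncollapsed unit balls \cite{hebey}, hence on every cover of a closed manifold. It also holds on Cartan--Hadamard manifolds, with $K$ depending only on $n$ \cite{hoffman-spruck}.

\begin{theorem}[Singularity theorem for slow expansion]\label{Th:Main}
Assume $\Sigma$ satisfies \eqref{Eq:Sobolev}. Suppose that for some $\theta\geq 0$,
\begin{align*}
H\leq n\,\theta\qquad\textnormal{and}\qquad (n-1)\,\theta<\Ch(\Sigma).
\end{align*}
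Then $\Life(\Sigma)$ is bounded by a finite constant depending only on $n$, $\theta$, $\Ch(\Sigma)$, and $K$.
\end{theorem}

Passing to the universal cover yields the following.

\begin{corollary}[Closed and negatively curved universes]\label{Cor:Closed}
Suppose $H\leq n\,\theta$, where $\theta\geq 0$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $\Sigma$ is compact and $(n-1)\,\theta<\Ch(\Sig)$, then $\Life(\Sigma)$ and the volume of $I^+(\Sigma)$ are bounded in terms of $(\Sigma,g_\Sigma)$ and $\theta$ alone.
\item If $\Sigma$ is complete with sectional curvature at most $-\kappa^2$, where $\kappa>\theta$, then $\Life(\Sigma)$ is bounded in terms of $n$, $\theta$, and $\kappa$ alone.
\end{enumerate}
\end{corollary}

\subsubsection{Sharpness and rigidity}
The threshold cannot be raised, and only one model attains it.

\begin{theorem}[Rigidity of the Milne universe]\label{Th:Rigidity}
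Let $\Sigma$ be compact. Suppose $H\leq n\,\theta$ and $(n-1)\,\theta=\Ch(\Sig)>0$. Then $\Life(\Sigma)=\infty$ if and only if $g_\Sigma$ has constant sectional curvature $-\theta^2$ and the normal exponential map is an isometry from
\begin{align}\label{Eq:Cone}
\big([0,\infty)\times\Sigma,\ \rmd s^2-(1+\theta s)^2\,g_\Sigma\big)
\end{align}
onto $J^+(\Sigma)$.
\end{theorem}

We add some comments on these statements.
\begin{itemize}
\item \textbf{Data.} As in Hawking's theorem, the hypotheses on $\Sigma$ concern a single instant, and the conclusion covers every observer. The trace-free part of the second fundamental form is arbitrary.
\item \textbf{Volume singularities.} Under the strong energy condition, the volume singularity theorems of \cite{garcia-heveling,braun} require a negative upper bound on $H$. In the smooth setting, Corollary \ref{Cor:Closed} allows a positive bound whenever $\pi_1(\Sigma)$ is nonamenable.
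\item \textbf{Matter.} For a hyperbolic Friedmann model, our threshold corresponds to zero energy density. In general, the criterion is compatible with ordinary matter. It is an open condition on $(g_\Sigma,H)$ in the uniform topology. Hence it holds, for instance, near all time-symmetric vacuum data on a connected sum of two or more copies of $S^2\times S^1$.
\end{itemize}

\subsubsection{Method}
Suppose a long geodesic maximizes the distance from $\Sigma$, and let $y$ be its midpoint. We restrict a function of the Lorentz distance to $y$ to the hypersurface $\Sigma$ and use it as a test function for the Cheeger constant. The obstacle is that a unit timelike gradient can have an arbitrarily large spatial part.

We control that part in $L^1$ by the flux of the gradient through $\Sigma$. The d'Alembert comparison across the cut locus, due to Beran et al.~\cite{beran} and sharpened by Braun \cite{braun}, moves this flux into the future of $\Sigma$. There it becomes a derivative along the normal geodesics of $\Sigma$, which can be integrated. Thus the relative boost of the two families of geodesics is never estimated pointwise.

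Pairing two distance functions with opposite comparison inequalities is familiar from the splitting theorem \cite{eschenburg,bgmos}. Here we use neither a line nor a maximum principle.

\subsection{Applications}
Let $\Sigma$ be compact. Fix a finite symmetric generating set of $\pi_1(\Sigma)$, and let $\beta(r)$ count the elements of word length at most $r$. Let $d$ be the degree of polynomial growth of $\beta$, with $d=\infty$ if $\pi_1(\Sigma)$ is not virtually nilpotent; see \S\ref{Sub:Groups}.

\subsubsection{Escape velocity}
A positive threshold also exists for many amenable groups.

\begin{theorem}[Positive escape velocity]\label{Th:Escape}
Let $(\Sigma,g_\Sigma)$ be closed with $d>n$. There are constants $H_*>0$ and $T_*<\infty$, depending only on $(\Sigma,g_\Sigma)$, such that $H\leq H_*$ implies $\Life(\Sigma)\leq T_*$.
\end{theorem}

\subsubsection{A Lorentzian Milnor theorem}
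Let $A(t)$ be the spatial volume at age $t$. By this we mean the $n$-dimensional area of the set of points at distance $t$ to the future of $\Sigma$, with the cut locus removed; see \eqref{Eq:Area}.

\begin{theorem}[Milnor-type inequality]\label{Th:Milnor}
Let $\Sigma$ be compact with $\Life(\Sigma)=\infty$. There are constants $c,C>0$ such that for all large $t$,
\begin{align}\label{Eq:Milnor}
\beta\Big(\frac{c\,t}{1+A(t)}\Big)\leq C\,(t\log t)^n.
\end{align}
Moreover, the following hold.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $d>n$, the \emph{expansion exponent} $\mathsf{e}:=\liminf_{t\to\infty}\log A(t)/\log t$ is at least $1-n/d$. In particular, bounded spatial volume forces $d\leq n$, and $\mathsf{e}<1$ forces $\pi_1(\Sigma)$ to be virtually nilpotent.
\item If $\pi_1(\Sigma)$ has exponential growth, then $A(t)\geq c\,t/\log t$ for all large $t$.
\item If $\pi_1(\Sigma)$ is nonamenable, then $A(t)\geq c\,t$ for all large $t$.
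\end{enumerate}
\end{theorem}

For static products, this recovers Milnor's theorem for closed manifolds. The exponent $1$ in (i) and (ii) is optimal by Example \ref{Ex:Sol}. In the physical dimension, we obtain a classification.

\begin{corollary}[Slowly expanding topologies]\label{Cor:Three}
Let $\Sigma$ be a closed, connected, orientable $3$-manifold. Consider all spacetimes as in \S\ref{Sub:Objective} in which $\Sigma$, with any metric, is a Cauchy hypersurface of infinite lifetime.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item One of them has bounded spatial volume if and only if $\Sigma$ admits a metric of nonnegative Ricci curvature.
\item One of them has $\mathsf{e}<1$ if and only if $\Sigma$ admits a metric of nonnegative Ricci curvature or a $\mathrm{Nil}$ geometry.
\end{enumerate}
If $\Sigma$ admits no metric of nonnegative Ricci curvature, Theorem \ref{Th:Escape} applies to every metric on $\Sigma$.
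\end{corollary}

\begin{remark}[Scope]
Our lifetime bounds are not claimed to be optimal, and neither is the linear rate for nonamenable groups. For $\mathrm{Nil}$ manifolds, we only locate the infimal exponent in $[1/4,3/5]$. The proofs use the symmetry of $g$ and the Bishop inequality for its volume measure. We make no claim for the Finslerian or synthetic spacetimes of \cite{braun}.\fin
\end{remark}

\subsection{Organization}
In \S\ref{Ch:Prerequisites}, we state the known results we use. In \S\ref{Ch:Flux}, we prove the flux inequality and construct the test functions. Theorems \ref{Th:Main} and \ref{Th:Rigidity} are proved in \S\ref{Ch:Singularity}, and the results on fundamental groups in \S\ref{Ch:Applications}. Appendix \ref{App} contains an averaging lemma and the examples.

\section{Prerequisites}\label{Ch:Prerequisites}

Let $\meas$ be the volume measure of $g$. Let $l$ be the time separation, set to zero on pairs which are not causally related. The symbol $C_n$ denotes constants depending only on $n$. A function is \emph{antitone} if it is nonincreasing along future directed causal curves.

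\subsection{Lorentz distance from a Cauchy hypersurface}\label{Sub:Rays}
We refer to \cite{bee,treude-grant} for the facts in this subsection. The set $J^-(y)\cap J^+(\Sigma)$ is compact for every $y\in\mms$. The function
\begin{align*}
\tau(x):=\sup_{\alpha\in\Sigma} l(\alpha,x)
\end{align*}
is locally Lipschitz on $J^+(\Sigma)$, and its supremum is $\Life(\Sigma)$. For $x\leq y$ in $J^+(\Sigma)$,
\begin{align}\label{Eq:Steep}
\tau(x)+l(x,y)\leq\tau(y).
\end{align}
Sets such as $\{\tau<S\}$ are understood as subsets of $J^+(\Sigma)$.

Let $\gamma_\alpha$ be the future directed unit speed geodesic normal to $\Sigma$ at $\alpha$. We call $\gamma_\alpha\vert_{[0,L]}$ a \emph{$\Sigma$-segment} if $\tau(\gamma_\alpha(s))=s$ on $[0,L]$. Every point of $I^+(\Sigma)$ is the endpoint of a $\Sigma$-segment. The \emph{cut time} $b(\alpha)\in(0,\infty]$ is the supremum of the lengths of $\Sigma$-segments from $\alpha$. The set
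\begin{align*}
O:=\{(s,\alpha)\in[0,\infty)\times\Sigma : s<b(\alpha)\}
\end{align*}
is relatively open. The map $E(s,\alpha):=\gamma_\alpha(s)$ is a diffeomorphism from $O$ onto a relatively open subset of $J^+(\Sigma)$ of full measure. In these coordinates,
\begin{align}\label{Eq:Disintegration}
g=\rmd s^2-g_s,\qquad \rmd\meas=h_\alpha(s)\d s\d\hh(\alpha),
\end{align}
where $g_0=g_\Sigma$, $h_\alpha(0)=1$, and $h_\alpha'(0)=H(\alpha)$. For compact $\Sigma$, we set
\begin{align}\label{Eq:Area}
A(t):=\int_{\{b>t\}}h_\alpha(t)\d\hh(\alpha).
\end{align}

Let $\sigma$ be the trace-free part of the second fundamental form of the level sets of $\tau$. The Raychaudhuri equation reads
\begin{align}\label{Eq:Raychaudhuri}
n\,\big(h_\alpha^{1/n}\big)''=-\big[\vert\sigma\vert^2+\Ric(\dot\gamma_\alpha,\dot\gamma_\alpha)\big]\,h_\alpha^{1/n}\leq 0.
\end{align}
Hence, if $H\leq n\,\theta$ with $\theta\geq 0$,
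\begin{align}\label{Eq:Monotone}
\frac{h_\alpha(s)}{(1+\theta s)^n}\quad\textnormal{and}\quad\frac{h_\alpha(s)}{s^n}\quad\textnormal{are nonincreasing on }(0,b(\alpha)).
\end{align}
In particular, $h_\alpha(s)\leq(1+\theta s)^n$.

For a locally Lipschitz function $u$, we write $u':=g(\nabla\tau,\nabla u)$. This is the derivative $\partial_s u$ along the normal geodesics, and it is defined $\meas$-a.e.~on $I^+(\Sigma)$.

\begin{lemma}[Integration along normal geodesics]\label{Le:Rays}
Suppose $H\leq n\,\theta$ with $\theta\geq 0$. Let $u$ be a nonnegative antitone Borel function. Then for every $S>0$,
\begin{align}\label{Eq:Ray I}
\int_{\{\tau<S\}}u\d\meas\leq S\,(1+\theta S)^n\int_\Sigma u\d\hh.
\end{align}
If $u$ is also locally Lipschitz, then
\begin{align}\label{Eq:Ray II}
\int_{I^+(\Sigma)}\frac{\vert u'\vert}{(1+\theta\tau)^n}\d\meas\leq\int_\Sigma u\d\hh.
\end{align}
\end{lemma}

\begin{proof}
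The function $u\circ\gamma_\alpha$ is nonnegative and nonincreasing. Its values and its total variation are therefore at most $u(\alpha)$. Now use \eqref{Eq:Disintegration} and \eqref{Eq:Monotone}.
\end{proof}

\subsection{Lorentz distance to a point}\label{Sub:Point}
Fix $y\in\mms$ and let $\ell:=l(\cdot,y)$. This function is continuous and antitone on $\mms$. On $I^-(y)$ it is locally Lipschitz, and $-\nabla\ell$ is a future directed unit timelike vector $\meas$-a.e.

\begin{theorem}[D'Alembert comparison \cite{beran,braun,bgmos}]\label{Th:Comparison}
Every nonnegative Lipschitz function $\psi$ with compact support in $I^-(y)$ satisfies
\begin{align*}
-\int_\mms g(\nabla\psi,\nabla\ell)\d\meas\leq\int_\mms\frac{n}{\ell}\,\psi\d\meas.
\end{align*}
\end{theorem}

We also use the pointwise Bishop inequality, another consequence of the Raychaudhuri equation. The future directed unit timelike vectors $w$ at $y$ form a copy of hyperbolic $n$-space. The Jacobian of $(r,w)\mapsto\exp_y(-r\,w)$ is at most $r^n$ as long as the corresponding geodesic is maximizing.

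\subsection{Covers and growth of groups}\label{Sub:Groups}
Since $\mms$ is diffeomorphic to $\mathbf{R}\times\Sigma$, the preimage of $\Sigma$ in the universal cover $\widetilde{\mms}$ is $\Sig$. The pair $(\widetilde{\mms},\Sig)$ again satisfies our standing hypotheses. Causal curves lift, so $\tau$, $b$, and $h$ lift to the corresponding objects on the cover, and $\Life(\Sig)=\Life(\Sigma)$. We use the same symbols on both spaces.

A finitely generated virtually nilpotent group has $c\,r^d\leq\beta(r)\leq C\,r^d$ for $r\geq 1$, with an integer $d\geq 0$ \cite{bass}. Every other finitely generated group has $\beta(r)/r^k\to\infty$ for all $k$. This is Gromov's theorem \cite{gromov} in the form given by van den Dries--Wilkie \cite{vdd-wilkie}.

\begin{theorem}[Entropy rigidity \cite{ledrappier-wang}]\label{Th:LW}
Let $N$ be a closed Riemannian $n$-manifold with $\Ric\geq-(n-1)$. The exponential growth rate of the volume of balls in its universal cover is at most $n-1$. Equality holds if and only if $N$ has constant sectional curvature $-1$.
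\end{theorem}

\section{Test functions from Lorentz distance functions}\label{Ch:Flux}

\subsection{The flux inequality}
By a \emph{profile} we mean a convex function $G\in C^{1,1}_{\mathrm{loc}}([0,\infty))$ which, for some $r_0>0$, vanishes on $[0,r_0]$ and is smooth on $(r_0,\infty)$.

\begin{proposition}[Flux inequality]\label{Pr:Flux}
Let $y\in I^+(\Sigma)$, let $\ell:=l(\cdot,y)$, and let $G$ be a profile. Define
\begin{align*}
u:=G(\ell),\qquad Q:=G''(\ell)+\frac{n}{\ell}\,G'(\ell),
\end{align*}
with $Q:=0$ on $\{\ell\leq r_0\}$. Then $\vert u'\vert\geq G'(\ell)$ holds $\meas$-a.e.~on $I^+(\Sigma)$. Moreover, every nonnegative Lipschitz function $f$ on $[0,\infty)$ satisfies
\begin{align}\label{Eq:Flux}
\begin{split}
&f(0)\,\max\Big\{\int_\Sigma\vert\nabla^\Sigma u\vert\d\hh,\ \int_\Sigma G'(\ell)\d\hh\Big\}\\
&\qquad\qquad\leq-\int_{I^+(\Sigma)}f'(\tau)\,\vert u'\vert\d\meas+\int_{I^+(\Sigma)}f(\tau)\,Q\d\meas.
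\end{split}
\end{align}
\end{proposition}

\begin{proof}
The functions $u$ and $G'(\ell)$ are antitone and locally Lipschitz on $\mms$. Their supports meet $J^+(\Sigma)$ in a compact subset of $I^-(y)$.

In the coordinates \eqref{Eq:Disintegration}, write $u_s:=u\circ E(s,\cdot)$ and $\ell_s:=\ell\circ E(s,\cdot)$. The eikonal equation for $\ell$ reads $\vert\ell'\vert^2=1+\vert\rmd\ell_s\vert_{g_s}^2$. Multiplying by $G'(\ell)^2$, we obtain
\begin{align}\label{Eq:Eikonal}
\vert u'\vert^2=G'(\ell)^2+\vert\rmd u_s\vert_{g_s}^2\qquad\meas\textnormal{-a.e.~on }I^+(\Sigma).
\end{align}
This gives the first claim.

For $\eta>0$, set $\chi:=f(\tau)\min\{\tau/\eta,1\}$ on $J^+(\Sigma)$ and $\chi:=0$ elsewhere. Apply Theorem \ref{Th:Comparison} to $\psi:=\chi\,G'(\ell)$. Since $g(\nabla\ell,\nabla\ell)=1$, this yields
\begin{align*}
-\int_\mms g(\nabla\chi,\nabla u)\d\meas\leq\int_\mms\chi\,Q\d\meas.
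\end{align*}
We have $-g(\nabla\tau,\nabla u)=\vert u'\vert$ and $Q\geq 0$. Therefore,
\begin{align*}
\frac{1}{\eta}\int_{\{\tau<\eta\}}f(\tau)\,\vert u'\vert\d\meas
&\leq-\int_{I^+(\Sigma)}f'(\tau)\min\{\tau/\eta,1\}\,\vert u'\vert\d\meas\\
&\qquad+\int_{I^+(\Sigma)}f(\tau)\,Q\d\meas.
\end{align*}
As $\eta\to 0$, the right-hand side converges to that of \eqref{Eq:Flux} by dominated convergence.

Let $Z$ be a precompact open neighborhood of $\Sigma\cap\supp u$ in $\Sigma$. For small $\eta$ we have $[0,\eta]\times\overline{Z}\subset O$. The left-hand side is then at least
\begin{align*}
\frac{1}{\eta}\int_0^\eta f(s)\int_Z\vert u'\vert(\gamma_\alpha(s))\,h_\alpha(s)\d\hh(\alpha)\d s.
\end{align*}
By \eqref{Eq:Eikonal}, we may bound $\vert u'\vert$ from below by either $G'(\ell_s)$ or $\vert\rmd u_s\vert_{g_s}$. As $s\to 0$, the quantities $h_\alpha(s)$, $g_s$, $G'(\ell_s)$, and $u_s$ converge uniformly on $Z$ to their values at $s=0$. The first lower bound thus gives $f(0)\int_\Sigma G'(\ell)\d\hh$ in the limit. By lower semicontinuity of the total variation, the second gives at least $f(0)\int_\Sigma\vert\nabla^\Sigma u\vert\d\hh$.
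\end{proof}

\subsection{Size of the observable region}
The term involving $Q$ in \eqref{Eq:Flux} is an error term. To control it, we need an upper and a lower bound on the size of the past of $y$.

The Bishop inequality does not directly give the upper bound, because the space of timelike directions has infinite volume. We get around this by moving the vertex along a $\Sigma$-segment.

\begin{lemma}[Upper bounds]\label{Le:Upper}
Let $\gamma$ be a $\Sigma$-segment of length $2L$. Set $y:=\gamma(L)$, $\ell:=l(\cdot,y)$, and $D:=I^-(y)\cap I^+(\Sigma)$. Then
\begin{align*}
\meas[D]\leq C_n\,L^{n+1},\qquad \hh\big[\Sigma\cap\{\ell>L/2\}\big]\leq C_n\,L^n.
\end{align*}
\end{lemma}

\begin{proof}
For $x\in D$, consider $\phi_x(s):=l(x,\gamma(s))$ on $(L,2L)$. This function is positive and nondecreasing, and it is at most $2L$ by \eqref{Eq:Steep}. Hence the integral of $\phi_x'$ is at most $2L$. It follows that $\phi_x'(s)$ exists and is at most $4$ on a set of parameters $s$ of measure at least $L/2$. By Fubini's theorem, there is $s\in(L,2L)$ for which
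\begin{align*}
D_s:=\{x\in D:\phi_x'(s)\textnormal{ exists and is at most }4\}
\end{align*}
satisfies $\meas[D_s]\geq\meas[D]/2$.

Let $x\in D_s$. Take a maximizing geodesic from $x$ to $\gamma(s)$, with unit final velocity $w$. Let $z$ be a point on it shortly before $\gamma(s)$. Then $l(z,\cdot)$ is smooth near $\gamma(s)$ and has gradient $w$ there. The function $l(x,z)+l(z,\gamma(\cdot))$ touches $\phi_x$ from below at $s$. Consequently,
\begin{align*}
g(w,\dot\gamma(s))=\phi_x'(s)\leq 4.
\end{align*}
So $w$ lies in the hyperbolic ball of radius $\operatorname{arcosh}4$ around $\dot\gamma(s)$. Moreover, $x=\exp_{\gamma(s)}(-r\,w)$ with $r\leq 2L$. The Bishop inequality and the area formula give $\meas[D_s]\leq C_n\,L^{n+1}$, which proves the first bound.

For the second, apply Proposition \ref{Pr:Flux} with $f:=1$ and $G(r):=(r-L/4)_+^2$. Then $Q\leq 2(n+1)\,1_D$ on $I^+(\Sigma)$, while $G'(\ell)\geq L/2$ on $\{\ell>L/2\}$. Thus
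\begin{align*}
\frac{L}{2}\,\hh\big[\Sigma\cap\{\ell>L/2\}\big]\leq 2(n+1)\,\meas[D].
\end{align*}
The first bound now implies the second.
\end{proof}

The lower bound adapts the standard iteration by which a Sobolev inequality prevents Riemannian balls from collapsing, cf.~\cite{hebey}. It is the reason why our lifetime bounds depend only on the initial data.

\begin{lemma}[Lower bound]\label{Le:Lower}
Assume \eqref{Eq:Sobolev} and $H\leq n\,\theta$ with $\theta\geq 0$. There is $v=v(n,\theta,K)>0$ with the following property. If $\gamma$ is a $\Sigma$-segment of length $L\geq 2$ and $\ell:=l(\cdot,\gamma(L))$, then
\begin{align*}
\hh\big[\Sigma\cap\{\ell>L-1\}\big]\geq v.
\end{align*}
\end{lemma}

\begin{proof}
For $r\in(0,1]$, put $m(r):=\hh[\Sigma\cap\{\ell>L-r\}]$ and $u:=(\ell-L+r)_+^2$. By \eqref{Eq:Steep}, we have $u\leq r^2$ on $\Sigma$, and $\tau<r$ on $I^+(\Sigma)\cap\{\ell>L-r\}$. We apply Proposition \ref{Pr:Flux} with $f:=1$, and then \eqref{Eq:Ray I} to the indicator function of $\{\ell>L-r\}$. This gives
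\begin{align*}
\int_\Sigma\vert\nabla^\Sigma u\vert\d\hh\leq 2(n+1)\,\meas\big[I^+(\Sigma)\cap\{\ell>L-r\}\big]\leq 2(n+1)(1+\theta)^n\,r\,m(r).
\end{align*}
Since $u\geq r^2/4$ on $\{\ell>L-r/2\}$, the Sobolev inequality implies
\begin{align*}
\frac{r^2}{4}\,m(r/2)^{(n-1)/n}\leq K\,\big[2(n+1)(1+\theta)^n+1\big]\,r\,m(r).
\end{align*}
Set $\mu(r):=m(r)/r^n$ and $q:=1-1/n$. The last inequality becomes $\mu(r)\geq\lambda\,\mu(r/2)^q$, where $\lambda=\lambda(n,\theta,K)>0$. Iterating $j$ times,
\begin{align*}
\mu(1)\geq\lambda^{1+q+\dots+q^{j-1}}\,\mu(2^{-j})^{q^j}.
\end{align*}
The function $\ell$ is Lipschitz near $\gamma(0)$ and equals $L$ there. Hence $\mu$ is bounded away from zero near $r=0$. Letting $j\to\infty$ gives $m(1)\geq\lambda^n$.
\end{proof}

\subsection{Construction of the test functions}
We now choose a profile which grows exponentially at a slow rate. It then dominates the polynomial bounds of Lemma \ref{Le:Upper}, while its second derivative stays small. Exponential weights play a similar role in Brooks' spectral estimate \cite{brooks-growth}.

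\begin{proposition}[Test functions]\label{Pr:Test}
Assume \eqref{Eq:Sobolev} and $H\leq n\,\theta$ with $\theta\geq 0$. There is $C_0=C_0(n,\theta,K)$ with the following property. Let $R\geq 1$, set $L:=C_0\,R\log(2R)$, and suppose $\Life(\Sigma)>2L$. Then there is a nonnegative, antitone, locally Lipschitz function $u$ on $\mms$ such that $J^+(\Sigma)\cap\supp u$ is compact and the following hold.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item \textnormal{\textbf{Normalization.}} We have $\int_\Sigma u\d\hh=1$.
\item \textnormal{\textbf{Support.}} We have $\hh[\Sigma\cap\{u>0\}]\leq C_n\,L^n$.
\item \textnormal{\textbf{Decay.}} We have $u\leq R\,\vert u'\vert$ $\meas$-a.e.~on $I^+(\Sigma)$.
\item \textnormal{\textbf{Flux.}} Every bounded nonnegative Lipschitz function $f$ on $[0,\infty)$ satisfies
\begin{align}\label{Eq:Test}
\begin{split}
f(0)\int_\Sigma\vert\nabla^\Sigma u\vert\d\hh&\leq-\int_{I^+(\Sigma)}f'(\tau)\,\vert u'\vert\d\meas\\
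&\qquad+\frac{n+1}{R^2}\Big[\int_{I^+(\Sigma)}f(\tau)\,u\d\meas+\Vert f\Vert_\infty\Big].
\end{split}
\end{align}
\end{enumerate}
\end{proposition}

\begin{proof}
We take $C_0\geq 6$, so that $L\geq 4R\geq 4$. Choose a $\Sigma$-segment of length $2L$, and let $\ell$ and $D$ be as in Lemma \ref{Le:Upper}. Define
\begin{align*}
G(r):=\cosh\frac{(r-L/2)_+}{R}-1.
\end{align*}
For $r>L/2$, we have $G''=(G+1)/R^2$ and $G\leq R\,G'\leq G+1$. Since $L/2\geq R$, this implies
\begin{align}\label{Eq:Q}
Q\leq\frac{n+1}{R^2}\,\big[G(\ell)+1_D\big]\qquad\textnormal{on }I^+(\Sigma).
\end{align}

Let $N:=\int_\Sigma G(\ell)\d\hh$. Lemma \ref{Le:Lower} and the inequality $L/2-1\geq L/4$ give
\begin{align*}
N\geq v\,\Big[\cosh\frac{L}{4R}-1\Big]\geq v\,\Big[\frac{1}{2}\,(2R)^{C_0/4}-1\Big].
\end{align*}
On the other hand, $\meas[D]\leq C_n\,(C_0\,R\log(2R))^{n+1}$ by Lemma \ref{Le:Upper}. We can therefore fix $C_0$, depending only on $n$ and $v$, such that $N\geq\meas[D]$ for every $R\geq 1$.

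Set $u:=G(\ell)/N$. Then (i) holds by definition and (ii) by Lemma \ref{Le:Upper}. Item (iii) follows from $G\leq R\,G'$ and the first claim of Proposition \ref{Pr:Flux}. Finally, (iv) follows from \eqref{Eq:Flux} and \eqref{Eq:Q} after division by $N$.
\end{proof}

\section{Singularity theorem and rigidity}\label{Ch:Singularity}

\subsection{Finite lifetime}

\begin{proof}[Proof of Theorem \ref{Th:Main}]
The integral $\int_0^\infty(1+\theta s)^{-n}\d s$ equals $1/((n-1)\,\theta)$, which is read as $\infty$ if $\theta=0$. By hypothesis, there are $S,\delta>0$, depending only on $n$, $\theta$, and $\Ch(\Sigma)$, with
\begin{align*}
\Ch(\Sigma)\int_0^S(1+\theta s)^{-n}\d s\geq 1+\delta.
\end{align*}
Define $f(s):=\int_s^S(1+\theta r)^{-n}\d r$ for $s\leq S$ and $f(s):=0$ otherwise. Then $\Vert f\Vert_\infty\leq S$. Fix $R\geq 1$ so large that
\begin{align*}
\frac{n+1}{R^2}\,\big[S^2(1+\theta S)^n+S\big]<\delta.
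\end{align*}

Suppose $\Life(\Sigma)>2C_0\,R\log(2R)$, and let $u$ be given by Proposition \ref{Pr:Test}. The left-hand side of \eqref{Eq:Test} is at least $f(0)\,\Ch(\Sigma)\geq 1+\delta$. On the right-hand side, the first term is at most $1$ by \eqref{Eq:Ray II}, and the second is less than $\delta$ by \eqref{Eq:Ray I}. This is a contradiction. Hence $\Life(\Sigma)\leq 2C_0\,R\log(2R)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Closed}]
We apply Theorem \ref{Th:Main} to $(\widetilde{\mms},\Sig)$. In case (i), the volume bound then follows from \eqref{Eq:Ray I} on $\mms$ with $u:=1$. In case (ii), $\Sig$ is a Cartan--Hadamard manifold with $\Ch(\Sig)\geq(n-1)\,\kappa$ \cite{yau}, and the previous proof uses only a lower bound on the Cheeger constant.
\end{proof}

\begin{remark}[Variable mean curvature]
The same proof tolerates large values of $H$ on small sets. Assume \eqref{Eq:Sobolev} and that $H$ is bounded above. Let $\varphi$ be a bounded probability density on $[0,\infty)$ with compact support, and set
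\begin{align*}
\Phi(\alpha):=\sup_{s\geq 0}\,\varphi(s)\,\Big[1+\frac{H(\alpha)}{n}\,s\Big]_+^n.
\end{align*}
Suppose there is $\delta>0$ such that $\int_\Sigma\vert\nabla^\Sigma u\vert\d\hh\geq\int_\Sigma(\Phi+\delta)\,u\d\hh$ for all nonnegative Lipschitz $u$ with compact support. Then $\Life(\Sigma)<\infty$. Indeed, take $f(s):=\int_s^\infty\varphi$ in \eqref{Eq:Test}. By \eqref{Eq:Raychaudhuri}, we have $\varphi\,h_\alpha\leq\Phi(\alpha)$, so the first term on the right-hand side is at most $\int_\Sigma\Phi\,u\d\hh$. The second is again less than $\delta$ for large $R$.\fin
\end{remark}

\subsection{Descent to the compact quotient}
For the remaining results, we construct $u$ on the universal cover and sum it over the fibers.

\begin{lemma}[Fiber sums]\label{Le:Sum}
Let $\Sigma$ be compact. There are constants $a,C_1>0$, depending on $(\mms,g,\Sigma)$, with the following property. Let $u$ be any function given by Proposition \ref{Pr:Test} on $(\widetilde{\mms},\Sig)$. For $x\in J^+(\Sigma)$, let $W(x)$ be the sum of $u$ over all lifts of $x$. Then $W$ is antitone and locally Lipschitz, $\int_\Sigma W\d\hh=1$, and $W\leq C_1$ on $\{\tau\geq a\}$.
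\end{lemma}

\begin{proof}
The sum is locally finite because $J^+(\Sig)\cap\supp u$ is compact. Lifting a causal curve gives a bijection between the fibers over its endpoints, so $W$ is antitone. Its integral over $\Sigma$ equals that of $u$ over $\Sig$.

Choose $a>0$ with $[0,a]\times\Sigma\subset O$. The function $\alpha\mapsto\hh[\Sigma\cap I^-(\gamma_\alpha(a))]$ is positive. It is lower semicontinuous by Fatou's lemma, since the chronology relation is open. Hence it is at least $1/C_1$ for some $C_1>0$. If $\tau(x)\geq a$, then $\gamma_\alpha(a)\leq x$ for some $\alpha$. Thus $W\geq W(x)$ on $\Sigma\cap I^-(\gamma_\alpha(a))$, and integration gives $W(x)\leq C_1$.
\end{proof}

\subsection{The equality case}

\begin{proof}[Proof of Theorem \ref{Th:Rigidity}]
The cone \eqref{Eq:Cone} has infinite lifetime. Conversely, assume $\Life(\Sigma)=\infty$. By scaling, we may take $\theta=1$, so that $\Ch(\Sig)=n-1$. The function
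\begin{align*}
\rho_\alpha(s):=\frac{h_\alpha(s)}{(1+s)^n}
\end{align*}
is nonincreasing on $[0,b(\alpha))$ and starts at $1$. We will show that $b=\infty$ and $\rho=1$ everywhere.

\emph{Step 1. Saturation of the flux inequality.} Apply Proposition \ref{Pr:Test} on the universal cover with $R=j$, for each positive integer $j$. Let $W_j$ be the fiber sum of the resulting function, and set $w_j(s,\alpha):=W_j(\gamma_\alpha(s))$.

For $0\leq S<S'$, use \eqref{Eq:Test} with the compactly supported function $f$ determined by $-f'(s)=(1+s)^{-n}\,1_{[S,S']}(s)$. The left-hand side is at least
\begin{align*}
(n-1)\,f(0)=(1+S)^{1-n}-(1+S')^{1-n}.
\end{align*}
The error term tends to zero as $j\to\infty$ by \eqref{Eq:Ray I}. We write the main term in the coordinates \eqref{Eq:Disintegration} and sum over the fibers. Since $S'$ is arbitrary, we obtain
\begin{align}\label{Eq:Saturation}
\liminf_{j\to\infty}\int_{\{b>S\}}\int_S^{b(\alpha)}\rho_\alpha(s)\,\vert\partial_s w_j(s,\alpha)\vert\d s\d\hh(\alpha)\geq(1+S)^{1-n}
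\end{align}
for every $S\geq 0$.

Let $P$ be the set of all $x\in I^+(\Sigma)$ for which some $x'\in I^+(x)$ has $\limsup_j W_j(x')>0$. This set is open, and it contains $J^-(x)\cap I^+(\Sigma)$ whenever it contains $x$.

We claim $\tau$ is unbounded on $P$. The inner integral in \eqref{Eq:Saturation} is at most $w_j(S,\alpha)$, and this is at most $C_1$ when $S\geq a$. By the reverse Fatou lemma, there is $\alpha$ with $b(\alpha)>S$ and $\limsup_j w_j(S,\alpha)>0$. Then $\gamma_\alpha((0,S))\subset P$. As $S\geq a$ is arbitrary, the claim follows.

\emph{Step 2. There is no focusing in $P$.} Let $x=\gamma_\alpha(s)\in P$ with $s=\tau(x)$. We claim that $s<b(\alpha)$ and $\rho_\alpha(s)=1$. Suppose not. Choose $x'\in I^+(x)$, a number $\eta>0$, and a subsequence along which $W_j(x')\geq\eta$. Choose $s'>s$ so close to $s$ that $\gamma_\alpha(s')\in I^-(x')$. There are two cases.
\begin{itemize}
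\item Suppose $s=b(\alpha)$. Then $\tau(\gamma_\alpha(s'))>s'$. By continuity, $b(\omega)<s'$ for all $\omega$ in a neighborhood $V$ of $\alpha$. Set $s_\omega:=b(\omega)$ and $\delta:=1$.
\item Suppose $s<b(\alpha)$ and $\rho_\alpha(s)<1$. We may take $s'<b(\alpha)$. Since $O$ is open, there are $\delta>0$ and a neighborhood $V$ of $\alpha$ on which $b(\omega)>s'$ and $\rho_\omega(s')\leq 1-\delta$. Set $s_\omega:=s'$.
\end{itemize}
After shrinking $V$, we have $\gamma_\omega(s')\in I^-(x')$ for all $\omega\in V$. Hence $w_j(s_\omega,\omega)\geq\eta$ along the subsequence. In both cases $\rho_\omega\leq 1-\delta$ on the possibly empty interval $[s_\omega,b(\omega))$. Splitting the integral at $s_\omega$, we find for $\omega\in V$ that
\begin{align*}
\int_0^{b(\omega)}\rho_\omega\,\vert\partial_s w_j\vert\d s\leq w_j(0,\omega)-\delta\,w_j(s_\omega,\omega)\leq w_j(0,\omega)-\delta\,\eta.
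\end{align*}
For $\omega\notin V$, the same integral is at most $w_j(0,\omega)$. Its integral over $\Sigma$ is therefore at most $1-\delta\,\eta\,\hh[V]$. This contradicts \eqref{Eq:Saturation} for $S=0$.

It follows that $E$ maps an open set $P'\subset O$ diffeomorphically onto $P$. If $(s,\alpha)\in P'$, then $(0,s]\times\{\alpha\}\subset P'$, and $h_\alpha(r)=(1+r)^n$ for $r\leq s$. By \eqref{Eq:Raychaudhuri}, $\sigma$ vanishes along this segment. Thus $\partial_r g_r=2g_r/(1+r)$ there, and
\begin{align*}
E^*g=\rmd s^2-(1+s)^2\,g_\Sigma\qquad\textnormal{on }P'.
\end{align*}

\emph{Step 3. The set $P$ is all of $I^+(\Sigma)$.} Let $\mathcal{C}$ be $(0,\infty)\times\Sigma$ with this cone metric. We first show that $P'$ is a past set in $\mathcal{C}$.

Let $\zeta\colon[0,1]\to\mathcal{C}$ be a past directed timelike curve, and suppose $\zeta([0,r))\subset P'$ for some $r\in(0,1]$. Let $\varepsilon>0$ be the $s$-coordinate of $\zeta(1)$. On $[0,r)$, the curve $E\circ\zeta$ is past directed and timelike in $\mms$. It stays in
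\begin{align*}
J^-(E(\zeta(0)))\cap\{\tau\geq\varepsilon\},
\end{align*}
which is a compact subset of $P$. Hence $\zeta([0,r))$ lies in a compact subset of $P'$, and so $\zeta(r)\in P'$. Since $P'$ is open, a past directed timelike curve starting in $P'$ never leaves it.

In $\mathcal{C}$, we have $(s,\alpha)\ll(s',\alpha')$ as soon as $\log((1+s')/(1+s))>\diam\Sigma$. By Step 1, the $s$-coordinate is unbounded on $P'$. Therefore $P'=\mathcal{C}$. Thus $b=\infty$ everywhere, and $E$ is an isometry from \eqref{Eq:Cone} onto $J^+(\Sigma)$.

\emph{Step 4. The cross-section is hyperbolic.} On the cone, $\Ric(\partial_s,\cdot)=0$, and every $X$ tangent to $\Sigma$ has
\begin{align*}
\Ric(X,X)=\Ric_{g_\Sigma}(X,X)+(n-1)\,g_\Sigma(X,X).
\end{align*}
The strong energy condition, applied to $\lambda\,\partial_s+X$ with $\lambda$ large, gives $\Ric_{g_\Sigma}\geq-(n-1)$. Since $\Ch(\Sig)=n-1$, the volume $\mathcal{V}(r)$ of balls around a point of $\Sig$ obeys $\mathcal{V}'\geq(n-1)\,\mathcal{V}$ almost everywhere. Its exponential growth rate is therefore at least $n-1$. By Theorem \ref{Th:LW}, $g_\Sigma$ has constant curvature $-1$.
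\end{proof}

\section{Applications}\label{Ch:Applications}

From now on $\Sigma$ is compact, and Proposition \ref{Pr:Test} is always applied on the universal cover. The next lemma turns test functions into growth estimates. It is a version of the isoperimetric inequality of Coulhon--Saloff-Coste \cite{coulhon-saloff-coste}, and we include its proof in \S\ref{Sub:Averaging}.

\begin{lemma}[From test functions to growth]\label{Le:Growth}
There are $c_2,C_2>0$, depending only on $(\Sigma,g_\Sigma)$ and the generating set, with the following property. Let $u$ be a nonnegative Lipschitz function on $\Sig$ with compact support and integral $1$. If $r\geq 1$ and $r\int_{\Sig}\vert\nabla^\Sigma u\vert\d\hh\leq c_2$, then
\begin{align*}
\beta(r)\leq C_2\,\hh[\{u>0\}].
\end{align*}
\end{lemma}

\subsection{Escape velocity}

\begin{proof}[Proof of Theorem \ref{Th:Escape}]
Let $K$ be a Sobolev constant of $\Sig$, and let $C_0:=C_0(n,1,K)$. Suppose that for some $R\geq 1$,
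\begin{align}\label{Eq:Escape}
H\leq\frac{n}{R}\qquad\textnormal{and}\qquad\Life(\Sigma)>2C_0\,R\log(2R).
\end{align}
Since $H\leq n$, Proposition \ref{Pr:Test} applies with $\theta=1$ and provides $u$. We use \eqref{Eq:Test} with $f(s):=(1-s/R)_+$, and then Lemma \ref{Le:Rays} with $\theta=1/R$. This gives
\begin{align*}
\int_{\Sig}\vert\nabla^\Sigma u\vert\d\hh\leq\frac{2^n}{R}+\frac{n+1}{R^2}\,\big[2^nR+1\big]\leq\frac{C_n}{R}.
\end{align*}
For large $R$, Lemma \ref{Le:Growth} now implies $\beta(c\,R)\leq C\,(R\log(2R))^n$. The constants depend only on $(\Sigma,g_\Sigma)$ and the fixed generating set.

Since $d>n$, we have $\beta(r)\geq c'\,r^{n+1}$ for some $c'>0$ by \S\ref{Sub:Groups}. Hence there is $R$, depending only on $(\Sigma,g_\Sigma)$, for which \eqref{Eq:Escape} is impossible. Set $H_*:=n/R$ and $T_*:=2C_0\,R\log(2R)$.
\end{proof}

\subsection{Growth of the fundamental group}

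\begin{proof}[Proof of Theorem \ref{Th:Milnor}]
Let $t\geq\max\{a,2\}$, with $a$ from Lemma \ref{Le:Sum}. Since $H$ is bounded on $\Sigma$, Proposition \ref{Pr:Test} applies with $R:=2(n+1)\,t$. Let $u$ be the resulting function and $W$ its fiber sum. Let $f$ be continuous and affine on $[0,t]$ and on $[t,2t]$, with $f(0)=1$, $f(t)=2$, and $f=0$ on $[2t,\infty)$. The initial increase of $f$ will absorb the error term.

By Proposition \ref{Pr:Test}(iii) and the choice of $R$, the error term in \eqref{Eq:Test} is at most
\begin{align*}
\frac{1}{t}\int_{\{\tau<2t\}}\vert u'\vert\d\meas+\frac{1}{t}.
\end{align*}
The main term equals
\begin{align*}
-\frac{1}{t}\int_{\{\tau<t\}}\vert u'\vert\d\meas+\frac{2}{t}\int_{\{t<\tau<2t\}}\vert u'\vert\d\meas.
\end{align*}
Adding the two, we obtain
\begin{align*}
\int_{\Sig}\vert\nabla^\Sigma u\vert\d\hh\leq\frac{3}{t}\int_{\{t<\tau<2t\}}\vert u'\vert\d\meas+\frac{1}{t}.
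\end{align*}

By \eqref{Eq:Monotone}, we have $h_\alpha(s)\leq 2^n\,h_\alpha(t)$ for $t\leq s<\min\{2t,b(\alpha)\}$. We integrate along the normal geodesics, sum over the fibers, and apply Lemma \ref{Le:Sum}. This yields
\begin{align*}
\int_{\{t<\tau<2t\}}\vert u'\vert\d\meas\leq 2^n\int_{\Sigma\cap\{b>t\}}W(\gamma_\alpha(t))\,h_\alpha(t)\d\hh(\alpha)\leq 2^n\,C_1\,A(t).
\end{align*}
Consequently, for a constant $C$ independent of $t$,
\begin{align}\label{Eq:Gradient}
\Ch(\Sig)\leq\int_{\Sig}\vert\nabla^\Sigma u\vert\d\hh\leq C\,\frac{1+A(t)}{t}.
\end{align}

Proposition \ref{Pr:Test}(ii) gives $\hh[\Sig\cap\{u>0\}]\leq C\,(t\log t)^n$. Lemma \ref{Le:Growth} therefore proves \eqref{Eq:Milnor} whenever the argument of $\beta$ is at least $1$. Otherwise the left-hand side of \eqref{Eq:Milnor} equals $1$, and the inequality is trivial.

Item (iii) follows from \eqref{Eq:Gradient} and Brooks' theorem \cite{brooks-group}. Item (ii) follows by taking logarithms in \eqref{Eq:Milnor}. For (i), let $k$ be an integer with $n<k\leq d$. Then $\beta(r)\geq c_k\,r^k$ for some $c_k>0$, and \eqref{Eq:Milnor} gives
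\begin{align*}
1+A(t)\geq c_k'\,t^{1-n/k}\,(\log t)^{-n/k}
\end{align*}
for large $t$. Hence $\mathsf{e}\geq 1-n/k$. Take $k=d$ if $d$ is finite, and let $k\to\infty$ otherwise.
\end{proof}

\subsection{Three spatial dimensions}

\begin{proof}[Proof of Corollary \ref{Cor:Three}]
By geometrization, a closed orientable $3$-manifold with virtually nilpotent fundamental group is modeled on $S^3$, $S^2\times\mathbf{R}$, $\mathbf{R}^3$, or $\mathrm{Nil}$; see \cite{afw}. The respective degrees of growth are $0$, $1$, $3$, and $4$. The first three geometries have nonnegative Ricci curvature. Thus the necessity in (i) and (ii) follows from Theorem \ref{Th:Milnor}(i). The same list shows that $d>3$ if $\Sigma$ admits no metric of nonnegative Ricci curvature, which proves the last claim.

Conversely, if $g_\Sigma$ has nonnegative Ricci curvature, then $\rmd t^2-g_\Sigma$ obeys the strong energy condition and has constant spatial volume. If $\Sigma$ is a $\mathrm{Nil}$ manifold, Example \ref{Ex:Nil} has $\mathsf{e}=3/5$.
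\end{proof}

\appendix

\section{Complementary material}\label{App}

\subsection{Averaging over the fundamental group}\label{Sub:Averaging}

\begin{proof}[Proof of Lemma \ref{Le:Growth}]
Let $\Gamma$ be the group of deck transformations and $F\subset\Sig$ a precompact Borel fundamental domain. Choose a precompact, connected, smooth domain $U$ containing $F$ and its translates by the generators. For $\xi\in\Gamma$, let $m_\xi$ be the mean of $u$ on $\xi U$, and set
\begin{align*}
\bar u(\xi):=\int_{\xi F}u\d\hh,\qquad e(\xi):=\int_{\xi U}\vert u-m_\xi\vert\d\hh,\qquad \varepsilon:=\int_{\Sig}\vert\nabla^\Sigma u\vert\d\hh.
\end{align*}
Then $\sum_\xi\bar u(\xi)=1$. The translates of $U$ have bounded overlap, so the $L^1$-Poincar\'e inequality on $U$ gives $\sum_\xi e(\xi)\leq C\,\varepsilon$.

For every generator $\zeta$, both $\xi F$ and $\xi\zeta F$ lie in $\xi U$. Hence $\vert\bar u(\xi\zeta)-\bar u(\xi)\vert\leq 2e(\xi)$. By the triangle inequality, every $\zeta\in\Gamma$ of word length at most $r$ satisfies
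\begin{align}\label{Eq:Translate}
\sum_{\xi\in\Gamma}\vert\bar u(\xi\zeta)-\bar u(\xi)\vert\leq 2C\,r\,\varepsilon.
\end{align}

Let $B$ be the set of all $\xi$ with $\hh[\xi F\cap\{u>0\}]>\hh[F]/2$. Then $\#B\leq 2\,\hh[\{u>0\}]/\hh[F]$. If $\xi\notin B$, then $u$ vanishes on at least half of $\xi F$. In this case $m_\xi\,\hh[F]\leq 2e(\xi)$, and so $\bar u(\xi)\leq 3e(\xi)$. Averaging \eqref{Eq:Translate} over the $\beta(r)$ elements of length at most $r$ gives
\begin{align*}
\sum_{\xi\in B}\bar u(\xi)\leq 2C\,r\,\varepsilon+\frac{\#B}{\beta(r)}.
\end{align*}
Altogether, $1\leq 5C\,r\,\varepsilon+\#B/\beta(r)$. With $c_2:=1/(10C)$, we conclude that $\beta(r)\leq 2\,\#B$.
\end{proof}

\subsection{Slowly expanding examples}
We use spatially homogeneous metrics on $(0,\infty)\times\Sigma$ whose three principal scale factors are multiples of $t^{p_1}$, $t^{p_2}$, and $t^{p_3}$. Set $p:=p_1+p_2+p_3$. In the natural orthonormal frame $\partial_t,e_1,e_2,e_3$,
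\begin{align*}
t^2\,\Ric(\partial_t,\partial_t)&=p-(p_1^2+p_2^2+p_3^2),\\
t^2\,\Ric(e_i,e_i)&=p_i\,(p-1)+t^2\,\Ric_{g_t}(e_i,e_i).
\end{align*}
In both examples, the second fundamental form of a slice is a combination of $g_t$ and $X\otimes X$ with spatially constant coefficients, where $X$ is a geodesic, divergence-free unit vector field. The mixed components of $\Ric$ thus vanish by the Codazzi equation. The Cauchy hypersurface $\{t=1\}$ has infinite lifetime and expansion exponent $\mathsf{e}=p$.

\begin{example}[Sol geometry]\label{Ex:Sol}
Let $\Sigma$ be the quotient of $\mathrm{Sol}$ by a lattice. Its fundamental group has exponential growth. For $q\in(0,1)$, consider
\begin{align*}
g=\rmd t^2-q^{-1}\,t^2\,\rmd x^2-t^{2q}\,\big(\mathrm{e}^{2x}\,\rmd y^2+\mathrm{e}^{-2x}\,\rmd z^2\big).
\end{align*}
Then $t^2\,\Ric_{g_t}=\diag(-2q,0,0)$, and so
\begin{align*}
t^2\,\Ric=\diag\big(2q(1-q),\,0,\,2q^2,\,2q^2\big)\geq 0.
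\end{align*}
The exponent $\mathsf{e}=1+2q$ is arbitrarily close to $1$. Products with flat tori give the same exponents for all $n\geq 3$.\fin
\end{example}

\begin{example}[Nil geometry]\label{Ex:Nil}
The metric
\begin{align*}
g=\rmd t^2-t^{4/5}\,\big(\rmd x^2+\rmd y^2\big)-\frac{4}{25}\,t^{-2/5}\,(\rmd z-x\,\rmd y)^2
\end{align*}
is invariant under the full isometry group of $\mathrm{Nil}$. It therefore descends to $(0,\infty)\times\Sigma$ for every closed $\mathrm{Nil}$ manifold $\Sigma$. Here $25\,t^2\,\Ric_{g_t}=\diag(-2,-2,2)$, and so
\begin{align*}
25\,t^2\,\Ric=\diag(6,-6,-6,4).
\end{align*}
This form is nonnegative on timelike vectors, and $\mathsf{e}=3/5$.\fin
\end{example}

\end{document}
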